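\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Density of states for a Poisson potential]{Smoothness of the density of states for Schr\"odinger operators with a Poisson potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\textbf{Abstract}
\end{center}

\begin{quotation}
Let $H=-\Delta+\sum_{\xi}u(x-\xi)$, where $\xi$ runs over a Poisson process in $\R^d$ and $u$ is a smooth, radial, repulsive bump of compact support. Since only the positions of the bumps are random, Wegner's bound on the density of states does not apply to this operator. We prove that for $d\geq3$ its integrated density of states is infinitely differentiable, at every energy and for every intensity of the process. We also prove smoothness at all energies for continuum alloy-type operators in $d\geq2$, with no covering condition and no assumption of localization. The proof uses Hadamard's three circle theorem to turn a negligible absorption into a useful one.
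\end{quotation}

\section{Introduction}

Suppose that identical impurities are scattered in space independently of each other. How are the energy levels of a quantum particle distributed in such a medium? The question goes back to the work of Frisch, Lloyd and Lifshitz in the 1960s. The standard model is
\begin{equation}\label{poisson}
H=-\Delta+V,\qquad V(x)=\sum_{\xi\in\mathcal{P}}u(x-\xi),
\end{equation}
on $L^2(\R^d)$, where $\mathcal{P}$ is a Poisson process of constant intensity and $u\geq0$. The number of levels below $E$ per unit volume is the \emph{integrated density of states}
\[
\mathcal{N}(E)=\E\operatorname{Tr}\bigl(1_{[0,1]^d}\,1_{(-\infty,E]}(H)\,1_{[0,1]^d}\bigr).
\]
Its existence and its behavior at the bottom of the spectrum are classical (\cite{pf}, \cite{km}). Much less is known about its regularity.

The difficulty is best seen by comparison with the \emph{alloy-type} potential
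\begin{equation}\label{alloy}
V(x)=\sum_{j\in\Z^d}q_j\,u(x-j),
\end{equation}
with independent, identically distributed $q_j$. Here each eigenvalue is monotone in each $q_j$. An argument of Wegner \cite{wegner}, brought to its optimal continuum form by Combes, Hislop and Klopp \cite{chk}, shows that $\mathcal{N}$ is locally Lipschitz if $q_j$ has a bounded density of compact support. Higher regularity was proved for lattice models in one dimension \cite{st} and at strong disorder \cite{bckp}, for Cauchy variables (\cite{lloyd}, \cite{kk}), and for certain $u$ of infinite range \cite{chul}. For (\ref{alloy}) in $d\geq2$, the closest result is due to Dolai, Krishna and Mallick \cite{dkm}. They show that $\mathcal{N}$ is almost as smooth as the law of $q_j$, provided that the energy is in the region of localization and the translates of $u$ form a partition of unity. They leave it open whether this covering condition can be relaxed.

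The model (\ref{poisson}) has no coupling constants, and moving an impurity raises the potential in one place while lowering it in another. For this reason Germinet, Hislop and Klein \cite{ghk} had to prove localization at low energies without an a priori Wegner estimate, by the method of Bourgain and Kenig \cite{bk05}. The general theorem of Bourgain and Klein \cite{bk13} gives a logarithmic modulus of continuity, for bounded potentials and $d\leq3$. We know of no published result which shows that the measure $d\mathcal{N}$ has a density for (\ref{poisson}), when $d\geq2$ and $u$ has compact support.

Our first theorem shows that the density exists and is smooth.

\textbf{Assumption }$A1$. The function $u\in C_c^\infty(\R^d)$ is non-negative, not identically zero, and radial, $u(x)=U(|x|)$. The profile $U$ is non-increasing in a neighborhood of the right endpoint of its support.

\begin{theorem}\label{thm_poisson}
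Let $d\geq3$ and let $u$ satisfy Assumption $A1$. Then, for every intensity of $\mathcal{P}$, the integrated density of states of (\ref{poisson}) belongs to $C^\infty(\R)$.
\end{theorem}

In particular, $\mathcal{N}(E+\eps)-\mathcal{N}(E)\leq C\eps$ on bounded sets of energies. The theorem does not depend on the spectral type, so no derivative of $\mathcal{N}$ is singular at a mobility edge, if there is one.

Our main tool comes from Kargin's study of sums of random matrices \cite{kargin}. He estimates a difference of two Stieltjes transforms far from the real axis, and uses Hadamard's three circle theorem to carry the estimate toward the axis. Used in this way, the theorem stops at a logarithmic distance from the axis. We reach the axis by applying it to a different function, and only when this function can be reflected.

In the first step, we find rare clusters of impurities whose contraction lowers the energy. The sizes of these clusters serve as parameters. Giving the parameters a positive imaginary part produces absorption, and absorption makes the resolvent decay in space.

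Next, we fix a large box and consider a function $F$ of the operator which has positive imaginary part. If the average of $\im F$ over real parameters is not too small, then we can add absorption at the center of the box at a controlled relative cost. If it is very small, then $F$ almost extends across the real axis. Far from the axis, $F$ hardly depends on the center of the box, and the three circle theorem shows that the same is true on the axis. In this case absorption at the center is much cheaper than absorption in the whole box, and we trade one for the other.

By repeating this trade, we show that the averaged resolvent at $E+i\eta$ behaves as if the absorption were $\eta^{o(1)}$, outside a sparse random set. It is then close to the averaged resolvent of a system that is effectively finite, and for that system smoothness is easy.

The argument uses little about the model, and it also removes both restrictions of \cite{dkm} for smooth $u$.

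\begin{theorem}\label{thm_alloy}
Let $d\geq2$ and $0\leq u\in C_c^\infty(\R^d)$, $u\not\equiv0$. Suppose that the $q_j$ are bounded and that their law dominates a positive multiple of Lebesgue measure on some interval. Then the integrated density of states of $-\Delta+V$, with $V$ given by (\ref{alloy}), belongs to $C^\infty(\R)$.
\end{theorem}

Note that the support of $u$ can be arbitrarily small, and that the law of $q_j$ can have atoms.

The paper is organized as follows. Section \ref{sec_def} fixes the notation and states a general criterion for smoothness. Section \ref{sec_res} estimates the resolvent at complex values of the parameters. Section \ref{sec_had} contains the three circle argument, which is iterated in Section \ref{sec_stab}. The criterion is proved in Section \ref{sec_smooth} and verified for both models in Section \ref{sec_proof}. Section \ref{sec_concl} lists some questions that remain open.

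\section{Definitions and Notations}\label{sec_def}

We fix $d\geq2$ and $E_0>1$. We write $\Lambda_r(x)=\{x':|x'-x|_\infty\leq r\}$ and $\Lambda_r=\Lambda_r(0)$. Up to Section \ref{sec_proof}, distances are taken in the norm $|\cdot|_\infty$. The \emph{cell} of $v\in\Z^d$ is $Q_v=v+[-\frac12,\frac12)^d$. A function on $\Z^d$ is identified with the function on $\R^d$ that is constant on cells.

We consider operators
\begin{equation}\label{model}
H_t=-\Delta+V_t,\qquad V_t(x)=V^0(x)+\sum_{v\in\Z^d}W_v(x,t_v).
\end{equation}
The \emph{parameters} $t_v$ are independent standard Gaussian variables. The real functions $V^0$ and $W_v$ are determined by an \emph{environment} $(\omega_v)_{v\in\Z^d}$, which is an i.i.d.\ family independent of $t$. Their restrictions to a cell depend only on the $\omega_v$ within a fixed distance of that cell. We require that $V_t$ is non-negative and locally bounded for every real $t$, that $W_v(\cdot,t_v)$ is supported in $Q_v$, and that $W_v$ is smooth in $t_v$ with $|\partial_t^kW_v|\leq C_k$ for non-random $C_k$. Some of the $W_v$ may vanish. Put
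\[
D_t(x)=-\sum_v\partial_tW_v(x,t_v).
\]
This function may change sign. For $0<\kappa\leq1$, a cube is called \emph{$\kappa$-regular at $t$} if
\begin{equation}\label{regular}
\langle\psi,D_t\psi\rangle+\kappa^{-1}\|(H_t-E)\psi\|^2\geq\kappa\|\psi\|^2
\end{equation}
for all $|E|\leq E_0$ and all $\psi\in H^2(\R^d)$ supported in the cube. The property is preserved if we decrease $\kappa$ or shrink the cube. Since $V_t$ and $D_t$ are Lipschitz in $t$, it is also stable:
\begin{equation}\label{stable}
\text{$2\kappa$-regular at $t'$ and $|t-t'|\leq c\kappa$ on the cube}\ \Longrightarrow\ \text{$\kappa$-regular at $t$.}
\end{equation}

\textbf{Assumption }$A2$. For all $\eps,M>0$, the probability that $\Lambda_L(x)$ is not $L^{-\eps}$-regular at $t$ is $O(L^{-M})$ as $L\to\infty$, uniformly in $x$.

Let $g\in L^2$ be non-random and supported in $\Lambda_1$, with $\|g\|\leq1$. The \emph{averaged spectral measure} $\mu_g$ and its \emph{Stieltjes transform} are defined by
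\[
m(z)=\int\frac{\mu_g(d\lambda)}{\lambda-z}=\E\langle g,(H_t-z)^{-1}g\rangle .
\]
Let $J_L$ be the indicator of the complement of $\Lambda_L$, and put
\[
m_L(z)=\E\langle g,(H_t-iJ_L-z)^{-1}g\rangle .
\]

\begin{proposition}\label{prop_criterion}
Under Assumption $A2$, the measure $\mu_g$ has a $C^\infty$ density on $(-E_0+1,E_0-1)$. Each derivative of this density is bounded uniformly in $g$.
\end{proposition}

The functions $W_v$ are not analytic, so we use the usual almost analytic extension. For an integer $p\geq2$, to be chosen later, let
\[
W_v(x,t+is)=\sum_{k=0}^p\frac{(is)^k}{k!}\partial_t^kW_v(x,t).
\]
This defines $V_\tau$ and $H_\tau$ for $\tau=t+is$. We call the function $s=(s_v)$ a \emph{profile}. With $\bar\partial=\frac12(\partial_t+i\partial_s)$, we have for $|s|\leq1$
\begin{equation}\label{almost}
|\bar\partial W_v|\leq C|s|^p,\qquad|\partial\bar\partial W_v|\leq C|s|^{p-1}.
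\end{equation}

Constants $c,C>0$ may depend on the model, $E_0$ and $p$, but not on $g$. We write $z=E+i\eta$, and $O(\eta^\infty)$ means $O(\eta^M)$ for every $M$.

\section{A resolvent estimate for complex parameters}\label{sec_res}

The following estimate of Combes--Thomas type \cite{ct} says that, on regular cubes, a slowly varying profile $s$ acts as an absorption of strength $\kappa s$.

\begin{proposition}\label{prop_res}
There is $c_0>0$ with the following property. Let $\ell^{-1}\leq\delta\leq c_0\kappa$, $|E|\leq E_0$, and $X=H_{t+is}+Z-E-iA$, where
\begin{enumerate}
\item $0<s\leq\delta$, and $|\log(s_v/s_{v'})|\leq\delta$ whenever $|v-v'|_\infty=1$;
\item $A$ is a complex function with $|A|\leq2\re A\leq8$;
\item each cube $\Lambda_\ell(x)$ is $\kappa$-regular at $t$, or else $s\leq\delta\re A$ on it;
\item $Z$ is a bounded operator with $\|Z\|_s:=\|s^{-1/2}Zs^{-1/2}\|\leq\delta$.
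\end{enumerate}
Let $\Theta$ be a bounded smooth real function that commutes with $Z$ and satisfies $|\nabla\Theta|+|\Delta\Theta|\leq\delta s$. If $\psi$ is in the domain of $H_t$ and $\kappa s+\re A\geq\alpha$ on the support of $\psi$, where $0<\alpha\leq1$, then
\[
\|e^\Theta X\psi\|\geq c\alpha\|e^\Theta\psi\| .
\]
If $\kappa s+\re A\geq\alpha$ everywhere, then $X$ is invertible.
\end{proposition}

\textbf{Proof:} Put $T=H_t-E$, $\varphi=e^\Theta\psi$ and $\xi=e^\Theta X\psi$. Then
\begin{equation}\label{conj}
\xi=(T+V_{t+is}-V_t-iA+P)\varphi,\qquad P=Z+2\nabla\Theta\cdot\nabla+\Delta\Theta-|\nabla\Theta|^2 .
\end{equation}
By mollifying $\frac12\log s$ on the unit scale, we obtain a smooth $w>0$ with $|w^2/s-1|\leq C\delta$ and $|\nabla w|+|\Delta w|\leq C\delta w$. Let
\[
I=\|w\varphi\|^2+\|w\nabla\varphi\|^2,\qquad I_A=\langle\varphi,(\re A)\varphi\rangle .
\]
Note that $\|w^{-1}P\varphi\|^2\leq C\delta^2I$. We integrate by parts in $\langle w^2\varphi,T\varphi\rangle$ and use $V_t\geq0$ to get the first of the inequalities
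\begin{equation}\label{res1}
I\leq C\|w\varphi\|^2+C\|wT\varphi\|^2,\qquad\|wT\varphi\|^2\leq C\delta(\|\xi\|^2+I_A)+C\delta^2I .
\end{equation}
The second one follows from (\ref{conj}), because $w^2\leq2\delta$ and $|V_{t+is}-V_t|\leq C\delta$. Next, $\im V_{t+is}=-sD_t+O(s^2)$, so the imaginary part of $\langle\varphi,\xi\rangle$ gives
\begin{equation}\label{res2}
\|\varphi\|\,\|\xi\|\geq\langle w\varphi,D_tw\varphi\rangle+I_A-C\delta I .
\end{equation}

Take a smooth real $\chi$ supported in $\Lambda_1$ with $\int\chi^2=1$, and let $\chi_x=\ell^{-d/2}\chi((\cdot-x)/\ell)$. If $\Lambda_\ell(x)$ is regular, apply (\ref{regular}) to $\chi_xw\varphi$. Otherwise, use $D_t\geq\kappa-C$ and $w^2\leq2\delta\re A$. Now integrate over $x$. Since $\int\chi_x^2\,dx=1$ and $\int\|[\Delta,\chi_xw]\varphi\|^2dx\leq C\delta^2I$, we find
\begin{equation}\label{res3}
\langle w\varphi,D_tw\varphi\rangle\geq\kappa\|w\varphi\|^2-\frac2\kappa\|wT\varphi\|^2-\frac{C\delta^2}\kappa I-C\delta I_A .
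\end{equation}
For small $c_0$, inequalities (\ref{res1})--(\ref{res3}) imply
\[
\|\varphi\|\,\|\xi\|+\|\xi\|^2\geq c\kappa I+\tfrac12I_A\geq c\alpha\|\varphi\|^2,
\]
which proves the first claim. The transpose of $X$ has the same form, with $Z$ replaced by its transpose. Hence, in the last case, both $X$ and $X^*$ are bounded below. $\square$

\section{Hadamard's three circle theorem}\label{sec_had}

Let $R$ be large and $\rho=R^{-1/3}$. Fix a smooth $\chi_0:\R\to[0,1]$ that is supported in $(-1,1)$ and equals $1$ on $[-\frac12,\frac12]$. Let $\gamma(a,a')$ be the probability density proportional to
\[
\chi_0(a/\rho)\,\chi_0(a'/\rho^2)\exp\bigl(-R^{2d}(a^2+a'^2)/2\bigr).
\]
For a function of $\zeta=a+ib$ and $\zeta'=a'+ib'$, the symbol $\E_\gamma$ denotes its integral against $\gamma$ at $b=b'=0$. In the application, $b$ will be an absorption spread over a box and $b'$ an absorption at its center.

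\begin{proposition}\label{prop_had}
There is an integer $p=p(d)$ such that the following holds for every $C_*$ and all $R\geq R_0(C_*,d)$. Let $0<\sigma\leq\rho$, and let $F(\zeta,\zeta')$ be smooth in a neighborhood of
\[
\mathcal{D}_\sigma=\{|a|\leq2\rho,\ -\sigma/4\leq b\leq2\rho,\ |a'|\leq\rho^2,\ b'=0\}.
\]
Suppose that on $\mathcal{D}_\sigma$ we have $h:=\im F>0$ and
\begin{enumerate}
\item[(i)] $|\nabla F|\leq C_*\rho^{-1}(b+\sigma)^{-1}h$,
\item[(ii)] $|\bar\partial_\zeta F|+|\bar\partial_{\zeta'}F|+|\Delta_\zeta F|\leq C_*\rho^{-2}(b+\sigma)^{p-2}h$,
\item[(iii)] $|\partial_{a'}F|\leq\rho^ph$ whenever $b\geq\rho/64$.
\end{enumerate}
Then
\begin{equation}\label{trade}
\E_\gamma\partial_{b'}h-R^{-1}\E_\gamma\partial_bh\leq\exp(R^{3d})\,\E_\gamma h .
\end{equation}
\end{proposition}

We use the three circle theorem in the following form. If $\Psi$ is holomorphic on a closed disc of radius $4r$, and $M(\cdot)$ is its maximum modulus on concentric circles, then $M(2r)^2\leq M(r)M(4r)$. We also need an approximate reflection principle.

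\begin{lemma}\label{lem_reflect}
Let $r\leq1$ and let $\Phi$ be $C^1$ on $\{|\zeta|\leq2r,\ \im\zeta\geq0\}$. Suppose that $|\bar\partial\Phi|\leq\eps$, and that $|\im\Phi|+|\partial_a\im\Phi|\leq\eps$ on the diameter. Then there is a function $\Psi$, holomorphic for $|\zeta|<r$ and real on the real axis, such that $|\Phi-\Psi|\leq C\eps$ where both are defined.
\end{lemma}

\textbf{Proof:} Extend $\Phi$ to the lower half-disc by $\overline{\Phi(\bar\zeta)}$. The distributional $\bar\partial$-derivative of the extension is the sum of a function bounded by $\eps$ and a constant multiple of the measure $\im\Phi(a)\,da$ on the diameter. Multiply it by $\chi_0(|\zeta|/2r)$ and convolve with $1/(\pi\zeta)$. The result is bounded by $C\eps$. For the measure, this holds because its density is $O(\eps)$, vanishes at $\pm2r$, and has Lipschitz constant $O(\eps/r)$. Subtracting the convolution from the extension, we get a function $\Psi_0$ that is holomorphic for $|\zeta|<r$. Take $\Psi(\zeta)=\frac12(\Psi_0(\zeta)+\overline{\Psi_0(\bar\zeta)})$. $\square$

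\textbf{Proof of Proposition \ref{prop_had}:} Put $\eps=\rho^{p/2}$. Below, $K$ denotes an exponent that may change from line to line and depends only on $d$. In particular, it does not depend on $p$.

We may add a real constant to $F$ and multiply it by a positive one, so let $F(i\rho,0)=i$. By (i), $h(i\rho,a')$ lies between two positive constants. By (ii), $|\Delta_\zeta h|\leq h$ if $p>4$. Positive functions with this property satisfy Harnack's inequality, with an absolute constant, on discs of radius at most $1$ (\cite{gt}, Theorem 8.20). A chain of discs now gives an absolute integer $k\geq1$ such that
\begin{equation}\label{harnack}
c\Bigl(\frac{b+\sigma}\rho\Bigr)^k\leq h\leq C\Bigl(\frac\rho{b+\sigma}\Bigr)^k\qquad\text{for }|a|\leq\rho,\ 0\leq b\leq\rho .
\end{equation}
In this region, integration of (i) gives $|F|\leq Cb^{-k}$. If $p\geq k+8$, then (ii) gives
\begin{equation}\label{dbar}
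|\bar\partial_\zeta F|+|\bar\partial_{\zeta'}F|\leq\eps .
\end{equation}

For a smooth $\varphi(a,a')$ supported in $\{|a|\leq\rho,\ |a'|\leq\rho^2\}$, put $I_\varphi(b)=\iint\varphi F(a+ib,a')\,da\,da'$. By (\ref{dbar}),
\[
I_\varphi'(b)=-iI_{\partial_a\varphi}(b)+O(\|\varphi\|_\infty).
\]
We start from $|I_\varphi(b)|\leq Cb^{-k}\|\varphi\|_\infty$ and integrate this relation $k+1$ times, from $\rho$ down to $b$. This yields
\begin{equation}\label{weak}
|I_\varphi(b)|\leq R^K\|\varphi\|_{C^{k+1}},\qquad0\leq b\leq\rho .
\end{equation}

Let $\gamma_0=\gamma\,\chi_0(4a/\rho)\chi_0(4a'/\rho^2)$. Each derivative of $\gamma-\gamma_0$ is $O(e^{-R})$. Put $r=\rho/8$ and define, on the closed upper half-disc of radius $2r$,
\[
\Phi_1(\zeta)=\iint\gamma_0F(\zeta+a,a')\,da\,da',\qquad\Phi_2(\zeta)=\iint\gamma_0\,\partial_{a'}F(\zeta+a,a')\,da\,da' .
\]
Real derivatives can be moved onto $\gamma_0$. Hence (\ref{weak}) bounds $\Phi_1$, $\Phi_2$ and their first two derivatives in $\re\zeta$ by $R^K$, and (\ref{dbar}) gives $|\bar\partial\Phi_j|\leq R^K\eps$. The same two estimates show that
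\begin{equation}\label{cr}
\E_\gamma\partial_bh=\re\partial_a\Phi_1(0)+O(\eps),\qquad\E_\gamma\partial_{b'}h=\re\Phi_2(0)+O(\eps).
\end{equation}
Thus the left side of (\ref{trade}) is at most $R^K$, and we are done if $\E_\gamma h\geq\exp(-2R^{2d})$.

Suppose that $\E_\gamma h<\exp(-2R^{2d})$. We have $\gamma\geq\exp(-R^{2d})$ for $|a|\leq\rho/2$, $|a'|\leq\rho^2/2$. Since $h$ is positive, it follows that on the diameter
\[
|\im\Phi_j|+|\partial_a\im\Phi_j|\leq R^K\exp(R^{2d})\,\E_\gamma h\leq\eps .
\]
Lemma \ref{lem_reflect} provides $\Psi_1$ and $\Psi_2$ with $|\Phi_j-\Psi_j|\leq R^K\eps$. By symmetry, $|\Psi_j|\leq R^K$ in the whole disc $|\zeta|<r$.

By (iii) and (\ref{harnack}), $|\Psi_2|\leq R^K\eps$ on the circle with center $ir/4$ and radius $r/8$. The concentric circle of radius $r/4$ passes through $0$, and the one of radius $r/2$ lies in the disc. The three circle theorem gives $|\Psi_2(0)|\leq R^K\sqrt\eps$. Therefore
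\begin{equation}\label{center}
|\E_\gamma\partial_{b'}h|\leq R^K\sqrt\eps .
\end{equation}

The harmonic function $\im\Psi_1$ is odd in $b$, so
\[
\Psi_1'(0)=\frac4{\pi r}\int_0^\pi\im\Psi_1(re^{i\vartheta}/2)\sin\vartheta\,d\vartheta .
\]
Its value at $ir/4$ is the integral of the same boundary values against a kernel that lies between $0$ and $C\sin\vartheta$. This value is at least $c$ by (\ref{harnack}), while the boundary values are at least $-R^K\eps$. For large $p$ we conclude that $\Psi_1'(0)\geq c/r\geq1$. A difference quotient with step $\sqrt\eps$ shows that $|\partial_a\Phi_1(0)-\Psi_1'(0)|\leq R^K\sqrt\eps$. Choose $p$ so that $R^K\sqrt\eps\leq R^{-2}$. Then $\E_\gamma\partial_bh\geq\frac12$ by (\ref{cr}), and by (\ref{center}) the left side of (\ref{trade}) is negative. $\square$

\section{Stability of the averaged Stieltjes transform}\label{sec_stab}

The usual Combes--Thomas estimate shows that $m_L(z)$ is close to $m(z)$ when $L\gg\eta^{-1}$. Here we prove that a much smaller $L$ suffices.

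\begin{proposition}\label{prop_stab}
Under Assumption $A2$, we have $m(z)-m_L(z)=O(\eta^\infty)$ as $\eta\downarrow0$, uniformly in $|E|\leq E_0$, $L\geq\eta^{-1/(5d)}$ and $g$.
\end{proposition}

In this section $p$ is as in Proposition \ref{prop_had}, and
\begin{gather*}
R=\lfloor(\log\eta^{-1})^{1/(5d)}\rfloor,\qquad\rho=R^{-1/3},\qquad\kappa=R^{-1/4},\qquad\ell=R^{7d},\\
\sigma_k=(1+1/R)^k\exp(-R^{6d}),\qquad\sigma_*=\exp(-R^{4d}).
\end{gather*}
Thus $\sigma_0=O(\eta^\infty)$, while $\sigma_*=\eta^{o(1)}$. Let $n$ be the first index with $\sigma_n\geq\sigma_*$. Then $n\leq\ell$. We have $m-m_L=\E f(H_t)$, where
\[
f(Y)=\bigl\langle g,\bigl[(Y-z)^{-1}-(Y-iJ_L-z)^{-1}\bigr]g\bigr\rangle .
\]

First, we extract collective variables from $t$. Points $y\in R\Z^d$ will be called \emph{blocks}. Let $\theta_y$ be the indicator of $\Z^d\cap(y+[0,R)^d)$. Let $\phi_y(v)=e^{-|v-y|_\infty/R}$ for $|v-y|_\infty\leq\ell$, and $\phi_y(v)=0$ otherwise. Then $\sum_y\theta_y=1$, $\sum_y\phi_y\leq C$ and $\theta_y\leq3\phi_y$. The matrix $\sum_y(\phi_y\otimes\phi_y+\theta_y\otimes\theta_y)$ has norm at most $CR^d$, by the Schur test. Hence we can write
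\[
t=t'+\sum_y(a_y\phi_y+a_y'\theta_y),
\]
where all $a_y,a_y'$ are independent centered Gaussians of variance $R^{-2d}$, and $t'$ is an independent Gaussian field. The covariance of $t'$ vanishes at distances greater than $2\ell$.

The law of $(a_y,a'_y)$ is a mixture of $\gamma$ and another law, and the weight of the latter is at most $e^{-R}$. Call $y$ \emph{exceptional} if its pair is drawn from this other law. Call $y$ \emph{bad} if it is exceptional or if $\Lambda_{4\ell}(y)$ is not $2\kappa$-regular at $t'$. When there is no exceptional block within distance $6\ell$ of $y$, we have $|t-t'|\leq C\rho$ on this cube. By (\ref{stable}) and Assumption $A2$,
\begin{equation}\label{bad}
P\{y\text{ is bad}\}=O(R^{-M})\quad\text{for every }M .
\end{equation}
We now condition on the environment, on $t'$, and on the exceptional blocks and their pairs.

A \emph{state} $S$ consists of a profile $s$, a bounded operator $Z$, and a set of \emph{frozen} blocks with prescribed pairs $(a_y,a_y')$. Its \emph{value} $\mathcal{V}(S)$ is the average of $f(H_{t+is}+Z)$ over the other pairs, which are independent with density $\gamma$. In the initial state $S_0$, we have $s\equiv\sigma_0$, $Z=0$, and the exceptional blocks are frozen. The resolvent identity gives
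\begin{equation}\label{initial}
m-m_L=\E\mathcal{V}(S_0)+O(\sigma_0\eta^{-2}).
\end{equation}

We change the state by finitely many \emph{moves} $(k,y)$, where $0\leq k<n$ and $|y|_\infty<L/2$. They are taken in order of increasing $k$, and in a fixed order for each $k$. We keep a set of \emph{marked} blocks. Initially it consists of the bad blocks, the block $0$, and the blocks with $|y|_\infty\geq L/2$. The move $(k,y)$ is skipped if a marked block lies within distance $10\ell(k+1)$ of $y$. Otherwise it is \emph{attempted} and has one of two outcomes. Put
\[
\beta=\frac{\sigma_k}R\Bigl(\theta_y-\frac{\phi_y}R\Bigr).
\]

A \emph{success} replaces $s$ by $s+\beta$.

A \emph{failure} marks $y$ and produces any state of the following form. Choose $\lambda\in[0,1]$ and $(a+ib,a')\in\mathcal{D}_{\sigma_k}$. Replace $s$ by $\tilde s=s+\lambda\beta+b\phi_y$. Freeze $y$ at $(a,a')$, and freeze all other blocks within distance $4\ell$ of $y$ at points in the support of $\gamma$. Finally, add to $Z$ an operator $Z'$ on $L^2(\Lambda_{2\ell}(y))$ with $\|Z'\|_{\tilde s}\leq\rho$.

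\begin{lemma}\label{lem_states}
In each state that can be reached, and for all values of the pairs that are not frozen, conditions (1)--(4) of Proposition \ref{prop_res} hold with $\delta=3\rho$, both for $A=\eta$ and for $A=\eta+J_L$. When $(k,y)$ is attempted, $y$ is not frozen, and on $\Lambda_{3\ell}(y)$ we have $Z=0$ and $s=\sigma_k(1+O(1/R))$.
\end{lemma}

\textbf{Proof:} If $(k,y)$ is attempted, then every $(k',y')$ with $k'<k$ and $|y'-y|_\infty\leq10\ell$ was attempted and succeeded. So if $k(y)$ is the current number of successes at $y$, they occurred at stages $0,\dots,k(y)-1$, and $|k(y)-k(y')|\leq1$ for $|y-y'|_\infty\leq10\ell$. On the support of $\theta_y$, the terms with $\theta_y$ raise the profile to $\sigma_{k(y)}$. The terms with $\phi_{y'}$ lower it by at most $C\sigma_{k(y)+1}/R$. Hence, if the changes made by failures are ignored,
\begin{equation}\label{profile}
s=\sigma_{k(y)}(1+O(1/R))\quad\text{on the support of }\theta_y .
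\end{equation}
After a failure at $y$, no move is attempted within distance $10\ell$ of $y$. This proves the second claim. It also shows that the operators $Z'$ act in disjoint cubes, on which the profile does not change again. This gives (4).

The logarithm of $\phi_y$ is $1/R$-Lipschitz on its support. The jump of $\phi_y$ at the boundary of the support is $e^{-\ell/R}\leq\sigma_0/R$. Since $b\geq-\sigma_k/4$, neighboring values of the profile have ratio $1+O(1/R)$ after a failure as well. This gives (1).

Condition (2) is clear. For (3), if $s\equiv\sigma_0$ on $\Lambda_\ell(x)$, then $s\leq\delta\eta$ there. Otherwise $\Lambda_\ell(x)\subset\Lambda_{4\ell}(y)$ for some $y$ at which a move was attempted. No block within distance $10\ell$ of $y$ is bad. Hence $|t-t'|\leq C\rho$ on this cube, and (\ref{stable}) applies. $\square$

In particular, both resolvents in the definition of $f$ have norm at most $C/\eta$ in every state.

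\begin{lemma}\label{lem_move}
Suppose that a move is attempted in the state $S$. Let $S^+$ be the result of success, and let $\Gamma$ be the supremum of $|\mathcal{V}|$ over all results of failure. Then
\[
|\mathcal{V}(S)|\leq(1-e^{-R})\,|\mathcal{V}(S^+)|+e^{-R}\,\Gamma .
\]
\end{lemma}

\textbf{Proof:} Let the move be $(k,y)$. Fix the pairs of the other blocks within distance $4\ell$ of $y$. Let $\E'$ be the average over the more distant pairs that are not frozen. These pairs do not affect the potential in $\Lambda_{2\ell}(y)$. Let $t^0$ be the value of $t$ when $a_y=a_y'=0$, and put
\[
\tau=t^0+i(s+\lambda\beta)+\zeta\phi_y+\zeta'\theta_y .
\]
For $\Gamma'>\Gamma$ and $\vartheta\in\R$, define
\[
F(\zeta,\zeta';Z')=i\Gamma'+e^{i\vartheta}\,\E'f(H_\tau+Z+Z').
\]
By the definition of $\Gamma$, we have $\im F>0$ whenever $\lambda\in[0,1]$, $(\zeta,\zeta')\in\mathcal{D}_{\sigma_k}$ and $\|Z'\|_{\tilde s}\leq\rho$. We check that $F(\cdot,\cdot\,;0)$ satisfies the hypotheses of Proposition \ref{prop_had}, with $\sigma=\sigma_k$.

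The function $F$ is holomorphic in $Z'$. Carath\'eodory's coefficient bound for functions with positive imaginary part, together with polarization, bounds its differentials at $Z'=0$:
\begin{equation}\label{cara}
|dF[Y]|\leq2\rho^{-1}\|Y\|_{\tilde s}\,h,\qquad|d^2F[Y,Y']|\leq C\rho^{-2}\|Y\|_{\tilde s}\|Y'\|_{\tilde s}\,h .
\end{equation}
On the support of $\phi_y$ we have $\tilde s\leq C(b+\sigma_k)$ and $\phi_y/\tilde s\leq C/(b+\sigma_k)$. So the first derivatives of $V_\tau$ in $(\zeta,\zeta')$ have norm $\|\cdot\|_{\tilde s}$ at most $C/(b+\sigma_k)$. By (\ref{almost}), its $\bar\partial$-derivatives have norm at most $C(b+\sigma_k)^{p-1}$, and $\Delta_\zeta V_\tau$ has norm at most $C(b+\sigma_k)^{p-2}$. The chain rule and (\ref{cara}) give (i) and (ii).

For (iii), let $b\geq\rho/64$ and let $B$ be the interior of $\Lambda_{4R}(y)$. Then $\tilde s\geq c\rho$ on $B$. Suppose that $\psi\in L^2(B)$ solves $(H_\tau-z)\psi=0$ in $B$. Take a smooth cutoff $\chi$ that equals $1$ on $\Lambda_{3R}(y)$ and is supported in $\Lambda_{3R+1}(y)$. Take $\Theta$ supported in $\Lambda_{2R}(y)$ and equal to $c\rho^2R$ on $\Lambda_R(y)$, with $|\nabla\Theta|+|\Delta\Theta|\leq\rho\tilde s$. Proposition \ref{prop_res} and Caccioppoli's inequality give
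\[
c\kappa\rho\,\|e^\Theta\chi\psi\|\leq\|[\Delta,\chi]\psi\|\leq C\|\psi\|_{L^2(B)} .
\]
Hence $\|\psi\|_{L^2(\Lambda_R(y))}\leq\exp(-R^{1/4})\|\psi\|_{L^2(B)}$.

Let $\Pi$ be the orthogonal projection onto the closed subspace of $L^2(B)$ formed by these solutions. It does not depend on the distant pairs. The function $Y=\partial_{a'}V_\tau$ is supported in $\Lambda_R(y)$, so $\|Y\Pi\|_{\tilde s}\leq C\rho^{-1}\exp(-R^{1/4})$. Now $g$, $Z$ and $J_L$ vanish on $B$. So each of the two resolvents in $f$ maps $g$ to a function $\psi$ that is a solution in $B$, and $Y\psi=Y\Pi\psi$. It follows that $\partial_{a'}F=dF[Y]=dF[Y\Pi]$, and (\ref{cara}) gives (iii).

Put $\mathcal{I}(\lambda)=\E_\gamma h$. Proposition \ref{prop_had} now shows that
\[
\mathcal{I}'(\lambda)=\frac{\sigma_k}R\bigl(\E_\gamma\partial_{b'}h-R^{-1}\E_\gamma\partial_bh\bigr)\leq\exp(R^{3d}-R^{4d})\,\mathcal{I}(\lambda).
\]
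Therefore $\mathcal{I}(0)\geq(1-e^{-R})\mathcal{I}(1)$. After averaging over the pairs that we fixed, this reads
\[
e^{-R}\Gamma'+\im\Bigl(e^{i\vartheta}\bigl[\mathcal{V}(S)-(1-e^{-R})\mathcal{V}(S^+)\bigr]\Bigr)\geq0 .
\]
Since $\vartheta$ and $\Gamma'>\Gamma$ are arbitrary, the lemma follows. $\square$

\textbf{Proof of Proposition \ref{prop_stab}:} Attach to each move an independent coin that shows failure with probability $e^{-R}$. The coins determine which moves are attempted and which of them fail. By backward induction, Lemma \ref{lem_move} gives
\begin{equation}\label{coins}
|\mathcal{V}(S_0)|\leq\E_{\mathrm{coins}}\sup_S|\mathcal{V}(S)|,
\end{equation}
where $S$ runs over the final states that agree with the coins.

Tile $\R^d$ by cubes of side $\ell_1=20\ell^2$, one of them centered at $0$. Call a tile \emph{clean} if its distance from all initially marked blocks, and from all blocks with a failing coin, exceeds $\ell_1$. All moves at blocks within distance $2R$ of a clean tile succeed. By (\ref{profile}), in the final state $s\geq\sigma_*/2$ within distance $1$ of such a tile.

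Let $m_0=\lfloor L/(8\ell_1)\rfloor$, and consider self-avoiding paths of $m_0$ touching tiles that start at the origin. There are at most $3^{dm_0}$ of them, and they stay in $\Lambda_{L/4}$. We now remove the conditioning. Apart from a bounded number of tiles near $0$, each tile in $\Lambda_{L/4}$ fails to be clean with probability at most $\eps_R$, where $\eps_R\to0$ by (\ref{bad}). These events have a range of dependence $C\ell_1$. Hence the probability that some path has fewer than $m_0/2$ clean tiles is at most $(2\cdot3^d)^{m_0}\eps_R^{cm_0}\leq e^{-m_0}$.

Suppose that there is no such path. Assign to each tile the least number of clean tiles on a path from the origin to it, endpoints included, truncated at $m_0$. The values at two touching tiles differ by at most $1$, and they differ only if one of the two is clean. Mollify this step function on the unit scale and multiply it by $c\rho\sigma_*$. The resulting $\Theta$ satisfies $|\nabla\Theta|+|\Delta\Theta|\leq\rho s$. It is constant on $\Lambda_{2\ell}(y)$ for every marked $y$, so it commutes with $Z$. It vanishes on $\Lambda_1$, and outside $\Lambda_L$ it is at least $c\rho\sigma_*m_0\geq\sqrt L$. By the resolvent identity and Proposition \ref{prop_res},
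\[
|f(H_{t+is}+Z)|\leq C\eta^{-1}\|J_L(H_{t+is}+Z-z)^{-1}g\|\leq C\eta^{-2}e^{-\sqrt L}.
\]
In the remaining case we use $|f|\leq C/\eta$. The claim follows from (\ref{initial}) and (\ref{coins}). $\square$

\section{Smoothness of the averaged spectral measure}\label{sec_smooth}

In a finite system, derivatives in the energy can be transferred to the law of the parameters, as in \cite{dkm}. We do this by a shift of contour.

\textbf{Proof of Proposition \ref{prop_criterion}:} Fix $M$ and $|E|\leq E_0-1$, and let $\eta$ be small. We now take $p\geq4M+8$, $L=\eta^{-1/(4d)}$, $\kappa=L^{-1/2}$ and $\sigma=L^{-d}=\eta^{1/4}$. Let $\theta$ be the indicator of the set of cells that meet $\Lambda_L$. Write $t=t'+a\theta$, where $a$ is a centered Gaussian of variance $\sigma^2$, independent of $t'$. Let $\Omega$ be the event that $\Lambda_{3L}$ is $2\kappa$-regular at $t'$. We have $P\{|a|>1/L\}=O(\eta^\infty)$. Hence $P(\Omega^c)=O(\eta^\infty)$, by (\ref{stable}) and Assumption $A2$.

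For $\zeta=a+ib$ with $|a|\leq1/L$ and $0<b\leq\sigma$, put $Y(\zeta)=H_{t'+\zeta\theta}-iJ_L$. Then $Y(\zeta)=H_{t+ib}-iA$, with the constant profile $b$ and $A=(1+O(b))J_L$. On $\Omega$, Proposition \ref{prop_res} applies with $\ell=L$ and $\delta=1/L$. It gives
\begin{equation}\label{finite}
\|(Y(\zeta)-z)^{-1}\|\leq\frac C{\kappa b+\im z},\qquad|\re z|\leq E_0,\ 0\leq\im z\leq1 .
\end{equation}
The density $G$ of $a$ is entire, and $|G(a+ib)|\leq2G(a)$ for $0\leq b\leq\sigma$. Define
\[
\tilde m(z)=\E\,1_\Omega\int_{-1/L}^{1/L}G(a+i\sigma)\,\langle g,(Y(a+i\sigma)-z)^{-1}g\rangle\,da .
\]
Since $\kappa\sigma\gg\eta^{1/2}$, estimate (\ref{finite}) and the Neumann series show that $\tilde m$ is holomorphic and bounded by $\eta^{-1/2}$ in the disc $|z-E|\leq\eta^{1/2}$.

Let $|z-E-i\eta|\leq\eta/2$, and apply Green's formula in the rectangle $|a|\leq1/L$, $0\leq b\leq\sigma$. The lower side gives $m_L(z)+O(\eta^\infty)$. The vertical sides give $O(\eta^\infty)$. By (\ref{almost}) and (\ref{finite}), the area term is $O(\sigma^p\eta^{-2})$. Together with Proposition \ref{prop_stab}, this shows that $m-\tilde m=O(\eta^M)$ in this smaller disc.

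Take $M=j$ and use Cauchy's estimates in the two discs. We get
\[
|m^{(j)}(E+i\eta)|\leq C_j\,\eta^{-(j+1)/2},\qquad0<\eta\leq1,
\]
for every $j$. Given $k$, take $j=2k+3$ and integrate $k+3$ times, from $1$ down to $\eta$. This shows that $m^{(k)}$ is bounded up to the real axis. The Stieltjes inversion formula completes the proof. $\square$

\section{Proof of Theorems \ref{thm_poisson} and \ref{thm_alloy}}\label{sec_proof}

It remains to verify the criterion and to pass from vectors to traces.

\begin{proposition}\label{prop_models}
After a dilation of space and the addition of a constant, each operator in Theorems \ref{thm_poisson} and \ref{thm_alloy} has, for every $E_0$, a representation (\ref{model}) that satisfies Assumption $A2$.
\end{proposition}

We need a quantitative form of unique continuation. The bound of \cite{bk05} depends on $\sup V$, which is too costly for a Poisson potential when $d=3,4$. We use instead the energy identity and the Riccati construction of the weight that appear in Datchev's work \cite{datchev}. Below, $B_r$ is the Euclidean ball of radius $r$, and $\|\cdot\|_B$ is the norm of $L^2(B)$.

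\begin{lemma}\label{lem_uc}
Fix $0<r\leq1$. Let $l\geq2$, $0\leq V\in C^1$, $|E|\leq E_0$ and $T=-\Delta+V-E$. Suppose that
\[
\alpha^2\geq Cl^2\int_0^{4l}\sup_{|x|=\varrho}(1+V+|\nabla V|)\,d\varrho,
\]
where $C$ is large enough. Then, for $\psi\in H^2$,
\[
\|\psi\|_{B_l}\leq e^{C\alpha\log l}\bigl(\|\psi\|_{B_r}+\|T\psi\|_{B_{5l}}\bigr)+Cl^23^{-\alpha}\|\psi\|_{B_{5l}} .
\]
\end{lemma}

\textbf{Proof:} Let primes denote derivatives in $\mathsf{t}=\log|x|$, on the interval $[\log(r/4),\log4l]$. Put $q=|x|^2(V-E)$ and
\[
\mathsf{p}(\mathsf{t})=\alpha^2+\int_{\mathsf{t}}^{\log4l}\bigl(1+\sup\nolimits_{S^{d-1}}|q'|\bigr).
\]
By assumption, $\alpha^2\leq\mathsf{p}\leq2\alpha^2$. Solve $\varphi''+\varphi'^2=\mathsf{p}$ forward, with $\varphi'=\alpha$ at the left endpoint. By comparison, $\alpha\leq\varphi'\leq2\alpha$. Normalize $\varphi(\log l)=0$.

First, let $\psi$ be supported in the annulus $r/4\leq|x|\leq4l$. Put $k=e^{-\varphi}|x|^{(d-2)/2}\psi$ and $\xi=e^{-\varphi}|x|^{(d+2)/2}T\psi$. Then
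\[
-k''-2\varphi'k'+\bigl(-\Delta_{S^{d-1}}+\tfrac14(d-2)^2+q-\mathsf{p}\bigr)k=\xi .
\]
Multiply by $-2\bar k'$, take real parts, and integrate over the cylinder:
\[
\int4\varphi'|k'|^2+(q'-\mathsf{p}')|k|^2=-2\re\int\xi\bar k' .
\]
Since $q'-\mathsf{p}'\geq1$ and $\varphi'\geq1$, we get $\int|k|^2\leq\int|\xi|^2$. In the original variables,
\[
\bigl\|e^{-\varphi}|x|^{-1}\psi\bigr\|\leq\bigl\|e^{-\varphi}|x|\,T\psi\bigr\| .
\]
For general $\psi$, apply this to $\chi\psi$, where $\chi$ is supported in the annulus and equals $1$ for $r/2\leq|x|\leq3l$. The weight $e^{-\varphi}$ is at least $1$ for $|x|\leq l$, at most $3^{-\alpha}$ for $|x|\geq3l$, and at most $(4l/r)^{2\alpha}$ everywhere. By Caccioppoli's inequality, the inner and outer parts of $[\Delta,\chi]\psi$ are bounded by $C(\|\psi\|_B+\|T\psi\|_B)$, with $B=B_r$ and $B=B_{5l}$ respectively. The constant does not depend on $V$, because $V\geq0$. $\square$

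\textbf{Proof of Proposition \ref{prop_models}:} We begin with the Poisson model. Motion of impurities in a favorable direction was used for a Wegner estimate by Klopp, Loss, Nakamura and Stolz \cite{klns}, near the bottom of the spectrum of the random displacement model. We obtain such a direction at all energies by covering the unfavorable region with a high barrier.

Dilate space so that the right endpoint of the support of $U$ is $r=1/10$. Let $U$ be non-increasing on $[r_0,r]$, where $r/2<r_0<r$. Choose $r_1\in(r_0,r)$ with $U'(r_1)<0$, and put $r_2=r+r_1$. Let $n_1,\dots,n_J$ be a fine net on the unit sphere. For points $\xi_j$ with $|\xi_j-rn_j|\leq\eps$, consider
\[
D(x)=-\sum_{j=1}^Jn_j\cdot\nabla u(x-\xi_j).
\]
The $j$-th term can be negative only if $|x-\xi_j|<r_0$, or if $|x-\xi_j|\leq r$ and $(x-\xi_j)\cdot n_j<0$. In both cases $|x|\leq r+r_0+\eps<r_2$, for small $\eps$. If $|x|=r_2$ and $n_j$ is close to $x/|x|$, then the $j$-th term is close to $|U'(r_1)|$. So we can fix the net and $r_3\in(r_2,2r)$ such that, for all small $\eps$,
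\[
|D|\leq C,\qquad D\geq0\ \text{ outside }B_{r_2},\qquad D\geq c\ \text{ on }B_{r_3}\setminus B_{r_2}.
\]

Let $\chi$ be a cutoff that equals $1$ on $B_{r_2}$ and is supported in $B_{r_3}$. With $T=H-E$, integration by parts gives
\[
\int\chi^2(V-E)|\psi|^2\leq\re\langle\chi^2\psi,T\psi\rangle+\int|\nabla\chi|^2|\psi|^2 .
\]
If $V\geq E_0+1+\mathsf{h}$ on $B_{r_3}$, it follows that $\mathsf{h}\|\psi\|_{B_{r_2}}^2\leq\|T\psi\|_{Q_0}^2+C\|\psi\|^2_{B_{r_3}\setminus B_{r_2}}$. We fix $\mathsf{h}$ so large that this implies
\begin{equation}\label{cluster}
\langle\psi,D\psi\rangle+\|T\psi\|_{Q_0}^2\geq\|\psi\|_{B_{r_2}}^2 .
\end{equation}

In the $\eps$-ball around each $rn_j$, place a cylinder of height $\eps$ with axis parallel to $n_j$. For small $\eps$ these cylinders are disjoint. Call the cell $Q_0$ \emph{active} if
\begin{itemize}
\item each cylinder contains exactly one Poisson point $\xi_j$,
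\item the heights of these points in their cylinders differ by at most $\eps/2$, and
\item the other points of $Q_0$ create a potential at least $E_0+1+\mathsf{h}$ on $B_{r_3}$.
\end{itemize}
For a small fixed $\eps$, this event has positive probability. Indeed, for each $x\in\overline{B_{r_3}}$ there is an open set of $\xi\in Q_0$ outside the cylinders with $u(x-\xi)>0$. By compactness, the last condition is met by putting many points in each of finitely many small balls.

In an active cell, let $\omega_0$ record the other points, the transverse coordinates of the $\xi_j$, and the differences of their heights. Given $\omega_0$, the height of $\xi_1$ is uniform on an interval of length $\lambda\in[\eps/2,\eps]$. Write it as the upper endpoint minus $\lambda\mathcal{G}(t_0)$, where $\mathcal{G}$ is the standard normal distribution function and $t_0$ is an independent standard Gaussian. Then $W_0=\sum_ju(\cdot-\xi_j)$ is supported in $Q_0$, has bounded derivatives in $t_0$, and satisfies $-\partial_tW_0=\lambda\mathcal{G}'(t_0)D$. In an inactive cell, $\omega_0$ records all points and $W_0=0$. We do the same in every cell and let $V^0$ be the potential of the points that do not move. This is a representation (\ref{model}).

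Let $\mathcal{S}$ be the set of $v$ such that $Q_v$ is active and $|t_v|\leq1$. Each $v$ belongs to $\mathcal{S}$ independently, with the same positive probability. We multiply (\ref{cluster}) by $\lambda\mathcal{G}'\leq1$ and sum over the active cells:
\begin{equation}\label{observe}
\langle\psi,D_t\psi\rangle+\|T\psi\|^2\geq c\sum_{v\in\mathcal{S}}\|\psi\|_{v+B_{r_2}}^2 .
\end{equation}

Since $d\geq3$, we can choose $\nu$ with $1/d<\nu<2/(d+2)$. Put $l=(\log L)^\nu$, and group the cells into cubes of side $\lfloor l/\sqrt d\rfloor$. Consider the event that each of these cubes that meets $\Lambda_L(x)$ contains a point $v\in\mathcal{S}$, and has at most $Cl^d$ Poisson points within distance $5l$. For large $C$, its complement has probability at most $CL^de^{-cl^d}$, which is $O(L^{-M})$ for every $M$.

Each Poisson point contributes at most a constant to the integral in Lemma \ref{lem_uc}. So on this event the lemma applies around one point $v\in\mathcal{S}$ of each cube, with $\alpha=Cl^{1+d/2}$. The balls $v+B_l$ cover $\Lambda_L(x)$, and the balls $v+B_{5l}$ have bounded overlap. For $\psi$ supported in $\Lambda_L(x)$, we square the inequalities, add them, and absorb the last terms on the left:
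\[
\|\psi\|^2\leq e^{C\alpha\log l}\Bigl(\sum_{v\in\mathcal{S}}\|\psi\|_{v+B_{r_2}}^2+\|T\psi\|^2\Bigr).
\]
By the choice of $\nu$, we have $\alpha\log l=o(\log L)$. Together with (\ref{observe}), this proves Assumption $A2$.

For the alloy model, add a constant so that $V\geq0$. Contract space by an integer factor so that $u$ is supported in $Q_0$. At each $v\in\Z^d$, which now forms a sublattice of the sites, the coupling constant is with positive probability drawn from the uniform law on an interval $[q^+-\lambda,q^+]$. In that case we call $Q_v$ active and put $W_v=(q^+-\lambda\mathcal{G}(t_v))\,u(\cdot-v)$. All other coupling constants go into the environment. Then (\ref{observe}) holds, with $B_{r_2}$ replaced by a ball on which $u\geq c$. Since $V$ and $\nabla V$ are bounded, we can take $\alpha=Cl^{3/2}$. The same argument works with $\nu=3/5$, for every $d\geq2$. $\square$

\textbf{Proof of Theorems \ref{thm_poisson} and \ref{thm_alloy}:} The changes made in Proposition \ref{prop_models} do not affect the smoothness of $\mathcal{N}$. Choose a smooth real $\chi$ supported in $(-1,1)^d$ with $\sum_v\chi^2(\cdot-v)=1$. Put $g_k=2^{-d/2}\chi e^{i\pi k\cdot x}$ for $k\in\Z^d$. By stationarity,
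\[
d\mathcal{N}=\sum_{k\in\Z^d}\mu_{g_k}.
\]
Fix $E_0$ and let $\psi$ be a unit vector in the range of $1_{[0,E_0]}(H)$. Then $\|H^j\psi\|\leq E_0^j$ for all $j$. Interior elliptic regularity bounds $\|\chi\psi\|_{H^{2j}}$ by a polynomial in $\|V\|_{C^{2j}(\Lambda_2)}$, and this random variable has all moments. Since $\langle g_k,\psi\rangle$ is a Fourier coefficient of $\chi\psi$, we obtain $\mu_{g_k}([0,E_0])\leq C_j(1+|k|)^{-j}$ for every $j$.

Let $\varphi$ be smooth and supported in $(-E_0+1,E_0-1)$. By this bound and Proposition \ref{prop_criterion}, the Fourier transform of $\varphi\mu_{g_k}$ at $\xi\in\R$ is at most
\[
C_j\min\{(1+|k|)^{-2j},(1+|\xi|)^{-2j}\}\leq C_j(1+|k|)^{-j}(1+|\xi|)^{-j}.
\]
Summing over $k$, we see that the Fourier transform of $\varphi\,d\mathcal{N}$ decreases faster than any power. Since $\varphi$ and $E_0$ are arbitrary, $\mathcal{N}\in C^\infty(\R)$. $\square$

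\section{Concluding remarks}\label{sec_concl}

Theorem \ref{thm_poisson} does not cover $d=2$. Proposition \ref{prop_criterion} and the construction of active cells remain valid there. What is missing is the choice of $\nu$, since in the plane the loss in Lemma \ref{lem_uc} is not $L^{o(1)}$. A sharper unique continuation bound would settle this case.

The radial symmetry of $u$ was used only to construct the function $D$. We have not treated general shapes, attractive impurities, or hard obstacles.

Finally, the argument gives no useful control of the derivatives of $\mathcal{N}$ as their order grows or as the intensity tends to zero. In particular, it does not decide whether the density of states of (\ref{poisson}) is real analytic on $(0,\infty)$.

\end{document}
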